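\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cov}{Cov}
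\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diam}{diam}

\title[Finiteness of MME without domination in the center]{Finiteness of measures of maximal entropy without domination in the center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $C^\infty$ partially hyperbolic diffeomorphism with two-dimensional center, whose topological entropy exceeds its stable and unstable entropies, has finitely many ergodic measures of maximal entropy. No splitting of the center is assumed. The diffeomorphism is strongly positively recurrent, and the number of these measures is upper semicontinuous. In class $C^r$ the same holds with an entropy margin $\lambda^c/r$, and the factor $1/r$ is optimal. We extend the result to centers of any dimension. As an application, these conclusions hold for every $C^\infty$ diffeomorphism that is entropy-hyperbolic in the sense of Buzzi.
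\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Uniformly hyperbolic diffeomorphisms have finitely many ergodic measures of maximal entropy \cite{Bow75}. Beyond uniform hyperbolicity, Newhouse \cite{New89} used Yomdin's theory \cite{Yom87} to obtain existence for all $C^\infty$ maps. Buzzi, Crovisier and Sarig obtained finiteness \cite{BCS22a}, and later strong positive recurrence \cite{BCS22b,BCS25}, for $C^\infty$ surface diffeomorphisms with positive entropy. In higher dimension positive entropy is not enough, and one looks for an entropy inequality to replace it.

Let $f$ be a diffeomorphism of a closed manifold $M$ of dimension $d\ge2$, and let $h(f)$ be its topological entropy. An \emph{MME} is an ergodic invariant probability $\mu$ with $h_\mu(f)=h(f)$. Strong positive recurrence (\emph{SPR}) is recalled in Section~\ref{ss.pesin}. By \cite{BCS25}, it implies exponential mixing up to a period, large deviations and the almost sure invariance principle for the MMEs.

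\subsection*{Two-dimensional centers}

\begin{definition}
The diffeomorphism $f$ is \emph{partially hyperbolic} if there is a dominated splitting $TM=E^{ss}\oplus E^c\oplus E^{uu}$ with $E^{ss}$ uniformly contracted and $E^{uu}$ uniformly expanded. We allow $E^{ss}$ and $E^{uu}$ to be trivial.
\end{definition}

Let $h^u(f)$ be the topological entropy along the strong unstable foliation (Section~\ref{ss.unstable}), and let $h^s(f)=h^u(f^{-1})$. Mongez, Pacifico and Poletti \cite[Theorem A]{MPP25}, extending \cite{MP24}, considered $C^{1+}$ diffeomorphisms with $h(f)>\max\{h^u(f),h^s(f)\}$ whose center is a \emph{dominated sum of two line bundles}. They proved that the number of MMEs is finite and does not increase under $C^1$-small perturbations of class $C^{1+}$.

Domination inside the center excludes homoclinic tangencies. It also makes the center exponents continuous and the entropy upper semicontinuous as functions of the measure. Our first result removes this hypothesis. Put
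\[
\lambda^c(f)=\lim_{n\to\infty}\tfrac1n\log^+\|Df^n|E^c\|_\infty,\qquad
\lambda(f)=\lim_{n\to\infty}\tfrac1n\log\max_\pm\|Df^{\pm n}\|_\infty .
\]

\begin{main}\label{A}
Let $f$ be a $C^r$ partially hyperbolic diffeomorphism, $1<r\le\infty$, with $\dim E^c=2$. Suppose that
\begin{equation}\label{e.A}
h(f)>\max\Big\{h^u(f)+\frac{\lambda^c(f)}r,\ h^s(f)\Big\}.
\end{equation}
Then $f$ has a $C^r$ neighborhood $\cU$ such that:
\begin{enumerate}
\item[(a)] each $g\in\cU$ is SPR and has a finite, nonzero number of MMEs, all hyperbolic;
\item[(b)] no $g\in\cU$ has more MMEs than $f$;
\item[(c)] the topological entropy is continuous on $\cU$.
\end{enumerate}
\end{main}

For $r=\infty$, condition \eqref{e.A} is exactly the entropy condition of \cite{MPP25}. For finite $r$ the margin is needed on one side only, and $f$ may be replaced by $f^{-1}$. On surfaces one recovers the results of Burguet \cite{Bur24} and of Buzzi, Luo and Yang \cite{BLY24} on existence and on the number of MMEs.

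The theorem of \cite{MPP25} needs no margin and holds in a $C^1$ neighborhood. Neither feature survives without domination. We show in Section~\ref{s.examples} that $1/r$ cannot be replaced by a smaller constant, and that (b) is false for $C^1$ neighborhoods.

\subsection*{Centers of any dimension}

For larger centers we replace single strong unstable plaques by smooth families of plaques. Let $u=\dim E^{uu}$ and let $\D$ be the closed unit ball of $\R^u$. Write $\Cov_f(n,\rho,Y)$ for the least number of open $(n,\rho)$-Bowen balls covering $Y$. The norm $\|\cdot\|_*$ below is the $C^{r-1}$ norm of Section~\ref{ss.conv}.

\begin{definition}
For $1<r<\infty$, let $\cD^j_{r,K}(f)$ be the set of maps $\sigma:\D\times[0,1]^j\to M$, $(v,t)\mapsto\sigma(v,t)$, such that $\|D\sigma\|_*\le K$ and $\partial_v\sigma$ has image $E^{uu}$ and conorm at least $1/K$ everywhere. Define
\[
h^{u,j}_r(f)=\sup_{K,\rho>0}\ \limsup_{n\to\infty}\frac1n\log\sup_{\sigma\in\cD^j_{r,K}(f)}\Cov_f(n,\rho,\operatorname{im}\sigma).
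\]
This is nonincreasing in $r$. Put $h^{u,j}_\infty=\inf_r h^{u,j}_r$ and $h^{s,j}_r(f)=h^{u,j}_r(f^{-1})$.
\end{definition}

We have $h^{u,0}_r=h^u$ by Lemma~\ref{l.uniform}. So for $r=\infty$, Theorem~\ref{A} is the case $a=b=1$ of the following.

\begin{main}\label{B}
Let $f$ be a $C^r$ partially hyperbolic diffeomorphism, $2\le r\le\infty$, with $\dim E^c=a+b$ and $a,b\ge1$. Suppose that
\[
h(f)>\max\{h^{u,a-1}_r(f),\ h^{s,b-1}_r(f)\}+\frac{2d^3\lambda(f)}r .
\]
Then (a), (b) and (c) hold in a $C^r$ neighborhood of $f$. The MMEs have $a$ positive and $b$ negative center exponents.
\end{main}

\subsection*{Entropy-hyperbolic diffeomorphisms}

Theorem~\ref{B} applies in particular with $E^c=TM$, when no invariant splitting is assumed at all. In that case $h^{u,j}_\infty(f)$ is Buzzi's dimensional entropy $h^j_{\rm top}(f)$, the supremum of the entropies of $C^\infty$ singular $j$-disks. Indeed, the uniform and ordinary dimensional entropies agree for $C^\infty$ maps \cite{Buz09}. Buzzi calls $f$ \emph{entropy-hyperbolic} if $d_u+d_s=d$, where $d_u$ and $d_s$ are the least integers with
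\[
h^{d_u}_{\rm top}(f)=h^{d_s}_{\rm top}(f^{-1})=h(f).
\]
He introduced this class as a counterpart, in any dimension, of surface diffeomorphisms with positive entropy.

\begin{maincor}\label{C}
Every entropy-hyperbolic $C^\infty$ diffeomorphism has a $C^\infty$ neighborhood in which (a), (b) and (c) hold.
\end{maincor}

The closest earlier result is due to Burguet, Liao and Tong \cite{BLT26}. They obtain these conclusions for $C^\infty$ diffeomorphisms such that all but one of the exterior growth rates
\[
\Lambda_j(f)=\lim_{n\to\infty}\tfrac1n\log\|\wedge^jDf^n\|_\infty,\qquad 0\le j<d,
\]
are smaller than $h(f)$. They also prove continuity of exponents at non-maximal measures, which we do not discuss. See \cite{DL26} for related work on noninvertible maps.

In class $C^\infty$ our hypotheses involve entropies only, with no bound on derivatives. Our criterion, Theorem~\ref{t.criterion}, covers the above class (Remark~\ref{r.BLT}) and also works in finite smoothness. Section~\ref{s.examples} gives open sets where Theorem~\ref{A} applies while both the condition of \cite{BLT26} and the domination of \cite{MPP25} fail.

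We make no claim of optimality for the constant $2d^3$.

\begin{question}
What is the optimal margin in Theorem~\ref{B} when $r<\infty$ and $\dim E^c>2$?
\end{question}

\subsection*{Idea of the proofs}

Let $\nu_n\to\mu$ be ergodic measures whose entropies tend to $h(f)$. The main task is to show that their unstable spaces converge to those of $\mu$. From there, SPR follows as in \cite{BCS25}, and the bound on the number of MMEs follows as in \cite{MP24,MPP25}.

As in \cite{BCS22b,Bur24}, we split the limit into an expanding part and a remainder with little entropy. The principle that the remainder grows like an object of lower dimension comes from Ben Ovadia and Burguet \cite{BOB} and from \cite{BLT26}, where that growth is measured by exterior powers. Our implementation differs in three ways.

First, we cover unstable manifolds by \emph{strips}. These are $a$-parameter families of disks of fixed size, transverse to $E^{ss}\oplus E^c$. Only the parameter is subdivided, so Yomdin's loss involves only the center.

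Second, the points where a strip is thin are near-critical values of a map from the parameter cube to a Hilbert space of disks. They therefore lie near $(a-1)$-parameter families of plaques, whose entropy is controlled by hypothesis.

Third, where a strip is not thin, the parameter can be recovered from the orbit. No Yomdin loss is paid there.

\section{Preliminaries}

\subsection{Conventions}\label{ss.conv}
Until the proofs of the main theorems, $1<r<\infty$. Write $r=q+1+\alpha$ with $q\ge0$ an integer and $0<\alpha\le1$. For a map $F$ on a convex set, $\|F\|_*$ is the maximum of the norms $\|D^iF\|_\infty$, $0\le i\le q$, and of the $\alpha$-H\"older constant of $D^qF$. For maps into $M$ we use a fixed Euclidean embedding. The conorm of a linear map is $m(X)=\min_{|e|=1}|Xe|$. We put $E^{cs}=E^{ss}\oplus E^c$.

Perturbations of $f$, and their inverses, range over a fixed $C^r$-bounded set. Within this set, convergence and neighborhoods refer to the $C^1$ topology.

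Entropies are extended to finite measures by homogeneity. Thus $H_\zeta(\cP)=-\sum_{P\in\cP}\zeta(P)\log(\zeta(P)/|\zeta|)$, where $|\zeta|$ is the total mass. This is concave in $\zeta$. Restrictions $\zeta|T$ are not normalized.

\subsection{Hyperbolic measures and Pesin blocks}\label{ss.pesin}
Fix $\chi,\varepsilon>0$ and a dimension $k$. The \emph{Pesin block} $\cB_K(g)$ is the set of points $x$ whose orbit carries an invariant splitting $E^s\oplus E^u$, with $\dim E^u=k$, such that
\[
\max\big\{\|Dg^l|E^s(g^ix)\|,\ \|Dg^{-l}|E^u(g^ix)\|\big\}\le Ke^{-\chi l+\varepsilon|i|}\qquad(i\in\mathbb Z,\ l\ge0).
\]
Following \cite{BCS25}, $f$ is SPR if there is $\chi>0$ such that, for every $\varepsilon>0$, some Pesin block has measure bounded away from zero for all ergodic measures with entropy close enough to $h(f)$. (In \cite{BCS25} the dimension $k$ is allowed to vary within a block.)

A hyperbolic ergodic measure is \emph{homoclinically related} to a hyperbolic periodic orbit $O$ if, for almost every $x$, $W^u(x)$ has a transverse intersection with $W^s(O)$ and $W^s(x)$ has one with $W^u(O)$. By ergodicity, a set of positive measure suffices. We use the following facts on $C^r$ diffeomorphisms.

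\begin{enumerate}
\item[(P1)] Pesin stable and unstable manifolds are $C^r$. The set of pairs $(g,x)$ with $x\in\cB_K(g)$ is closed. If $\varepsilon$ is small in terms of $\chi$, $r$ and the bounds on $Dg^{\pm1}$, then on this set the local manifolds have uniform size and angle and vary continuously in the $C^1$ topology \cite{Rue79,BP07}.
\item[(P2)] A hyperbolic ergodic measure is homoclinically related to a periodic orbit, and its entropy is approximated by the entropies of hyperbolic sets \cite{Kat80,Gel16}. At most one hyperbolic MME is homoclinically related to a given orbit (\cite{BCS22a}; see \cite{Ova18,BCS25} for arbitrary dimension).
\item[(P3)] Let $\nu$ be ergodic for $g$, with conditional measures $\nu^u_x$ for a partition subordinate to the Pesin unstable manifolds. If $B^u(x,n,\rho)$ is the Bowen ball for the leaf metric, then almost everywhere \cite{LY85,Bro22}
\[
\lim_{\rho\to0}\liminf_{n\to\infty}-\tfrac1n\log\nu^u_x(B^u(x,n,\rho))=h_\nu(g).
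\]
\end{enumerate}

\subsection{Unstable entropy}\label{ss.unstable}
A \emph{plaque} is a closed ball in a strong unstable leaf. The unstable entropy $h^u(f)$ is the supremum of the topological entropies of plaques, computed with the leaf metric \cite{HHW17}. It is zero if $u=0$.

\begin{enumerate}
\item[(P4)] The function $h^u$ is upper semicontinuous in the $C^1$ topology \cite{HHW17,Yan21}. An ergodic measure of a $C^r$ partially hyperbolic diffeomorphism with no positive center exponent has entropy at most $h^u$ \cite{LY85,Bro22,HHW17}; see also \cite{HSX08}.
\end{enumerate}

\begin{lemma}\label{l.uniform}
$h^{u,0}_r(f)=h^u(f)$.
\end{lemma}

\begin{proof}
Leaves are $C^r$, and two points of a small plaque whose orbits stay close in $M$ stay close along the leaves. This gives $h^{u,0}_r\ge h^u$.

Conversely, let $b_n$ be the least number such that the $f^n$-image of every unit plaque is covered by $b_n$ unit plaques. Fix $c>h^u(f)$. For each $x$ there is $n(x)\ge1$ such that the $f^{n(x)}$-image of the unit plaque at $x$ is covered by at most $e^{cn(x)}$ plaques of radius $1/2$. For points near $x$, the same number of unit plaques suffices. By compactness there are finitely many $n_i$ with $b_n\le\max_ie^{cn_i}b_{n-n_i}$ for all large $n$. Hence $b_n=O(e^{cn})$. Since $f^{-1}$ contracts the leaves, $h^{u,0}_r(f)\le c$.
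\end{proof}

\subsection{Semi-algebraic sets}
The \emph{complexity} of a semi-algebraic set is a bound on the ambient dimension and on the number and degrees of the defining polynomials. The complexity of a map is that of its graph.

\begin{lemma}[Yomdin--Gromov, see \cite{Bur08,BN21}]\label{l.YG}
Let $Y\subset[-1,1]^N$ be compact and semi-algebraic, of dimension at most $j$, and let $\ell\ge1$. Then $Y$ is covered by the images of semi-algebraic $C^\ell$ maps $[0,1]^j\to Y$ whose derivatives of orders $1,\dots,\ell$ are bounded by $1$. Their number and complexity are bounded in terms of $j$, $\ell$ and the complexity of $Y$.
\end{lemma}

The next lemma is a variant of Yomdin's quantitative Sard theorem \cite{Yom83}. From now on $Q=[0,1]^a$.

\begin{lemma}\label{l.Sard}
Let $P$ be a polynomial of degree at most $\ell$ from $Q$ to a Hilbert space, with $\|DP\|\le1$, and let $0<\delta<1$. There is a compact semi-algebraic set $Y\subset Q$ of dimension less than $a$ such that
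\[
m(DP(t))\le\delta\quad\Longrightarrow\quad \operatorname{dist}(P(t),P(Y))\le C\delta^{1/a}.
\]
The constant $C$ and the complexity of $Y$ depend only on $a$ and $\ell$.
\end{lemma}

\begin{proof}
The coefficients of $P$ span a space of bounded dimension, in which we fix orthonormal coordinates. Replace $P$ by the immersion $t\mapsto(P(t),\delta t)$. Let $\Delta_I$ be the $a\times a$ minors of $DP$, let $n_0$ be their number, and put $\Delta=(\sum\Delta_I^2)^{1/2}>0$. At the points under consideration, $\Delta\le2^a\delta$. So each of them lies in $\partial Q$ or in one of the open sets
\[
U_I=\{t\in\operatorname{int}Q:\ \Delta<2^{a+1}\delta,\ \ 2n_0\Delta_I^2>\Delta^2\}.
\]
Take $Y=\partial Q\cup\bigcup_I\partial U_I$.

Let $t\in U_I$, and let $P_I:Q\to\R^a$ consist of the coordinates of $P$ indexed by $I$. It is a local diffeomorphism on $U_I$, and $P_I(U_I)$ has volume at most $2^{a+1}\delta$. Hence some $z\notin P_I(U_I)$ lies within $C\delta^{1/a}$ of $P_I(t)$. Lift the segment from $P_I(t)$ to $z$ to a path in $U_I$ starting at $t$. The maximal lift does not reach the end of the segment, so it accumulates at some $t'\in\partial U_I$. By Cramer's rule, $DP\,(DP_I)^{-1}$ is bounded on $U_I$ in terms of $a$ and $\ell$. Therefore $|P(t)-P(t')|\le C\delta^{1/a}$.
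\end{proof}

\section{Reparametrization of strips}

Fix $1\le a\le d-u$, and assume $r\ge2$ if $a\ge2$. Write $\R^d=\R^u\times\R^{d-u}$ and $\cO=\{(v,z):|v|,|z|\le1/4\}$. For $\phi:\D\times Q\to\R^{d-u}$ put
\[
\Gamma_\phi(v,t)=(v,\phi(v,t)),\qquad N(\phi)=\|\partial_t\phi\|_* .
\]

\begin{definition}
A point $(v,t)$ is \emph{marked} for $\phi$ if $\Gamma_\phi(v,t)\in\cO$. The map $\phi$ is a \emph{strip} if it has a marked point, $\|\partial_v\phi\|_*\le1$ and $N(\phi)\le1$.
\end{definition}

The set of strips is compact in the $C^1$ topology, and the images of the maps $\Gamma_\phi$ lie in the ball of radius $d+3$. Given $\tau,\eta>0$ and $\Lambda,\Lambda'\ge1$, a map $G$ from this ball to $\R^d$ is \emph{admissible} if $G(v,z)=G(0)+(Bv,Az)+U(v,z)$, where
\[
\|B^{-1}\|\max\{1,\|A\|\}\le\tau,\qquad \|A\|\le\Lambda,\qquad\|A^{-1}\|\le\Lambda',\qquad\|DU\|_*\le\eta .
\]
If $u=0$, read $\|B^{-1}\|=0$. Put $S=\lceil(\Lambda/\tau)^{1/r}\rceil$ and divide $Q$ into $S^a$ \emph{cells} of side $1/S$. We write $\|V\|_{\Lip}=\|V\|_\infty+\Lip V$.

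\begin{lemma}\label{l.step}
There are $\tau,C_0>0$, depending only on $r$ and $d$, such that for all $\Lambda,\Lambda'$ there are $\eta,K_0>0$ with the following property. For every admissible $G$ and every strip $\phi$ there is a finite family of maps $\theta:Q\to Q$. Each comes with a strip $\phi_\theta$ and a $C^1$ self-map $\Xi_\theta$ of $\D\times Q$ with second coordinate $\theta(t)$, and:
\begin{enumerate}
\item[(i)] $\Gamma_{\phi_\theta}=G\circ\Gamma_\phi\circ\Xi_\theta$ and $\Lip\Xi_\theta\le1/2$. Every marked point of $\phi$ that $G\circ\Gamma_\phi$ sends into $\cO$ equals $\Xi_\theta(v',t')$ for some $\theta$ and some marked point $(v',t')$ of $\phi_\theta$.
\item[(ii)] Each $\theta$ is semi-algebraic of complexity at most $C_0$, and is attached to a cell containing its image. At most $C_0$ maps are attached to each cell.
\item[(iii)] $\partial_t\phi_\theta=\tilde A\,(\partial_t\phi\circ\Xi_\theta)\,D\theta$ for a matrix function $\tilde A$ with $\|\tilde A\|\le2\Lambda$ and $\|\tilde A^{-1}\|\le2\Lambda'$.
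\item[(iv)] If $a\ge2$, then for all $t\in Q$ and $e\in\R^a$,
\[
\Lip\big(\partial_t\phi_\theta(\cdot,t)e\big)\le\tfrac16\big\|\partial_t\phi(\cdot,\theta(t))\,D\theta(t)e\big\|_{\Lip}.
\]
\item[(v)] If $a=1$, each $\theta$ is affine with $|\theta'|\ge1/K_0$, and the choice in (i) can be made so that
\[
N(\phi_\theta)\le\tfrac12N(\phi)+K_0|\partial_t\phi_\theta(v',t')|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Constants $C$ depend only on $r,d$, while $O(\cdot)$ may also depend on $\Lambda$. We choose a small $\kappa=\kappa(r,d)$, then $\tau$, then $\eta$. Write $N=N(\phi)$ and $s=1/S$. We may assume that some marked point $(v_0,t_0)$ is sent to a point $(v_0',z_0')\in\cO$, since otherwise the empty family works.

\emph{Step 1: graph transform.} Let $U_1$ be the first component of $U$. The first coordinate of $G\Gamma_\phi(\xi,t)$ equals $v$ if and only if
\[
\xi=v_0+B^{-1}\big(v-v_0'-U_1\Gamma_\phi(\xi,t)+U_1\Gamma_\phi(v_0,t_0)\big).
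\]
For $(v,t)\in\D\times Q$, the right side is a contraction from $\D$ into $\frac12\D$. Let $\xi(v,t)$ be its fixed point. Implicit differentiation gives $\|D\xi-(B^{-1},0)\|_*=O(\eta)$, and $\partial_t\xi=E_1\,\partial_t\phi(\xi,t)$ with $\|E_1\|_*=O(\eta)$.

Fix a cell and let $\iota$ be the homothety from $Q$ onto it. Put $\Xi(v,t)=(\xi(v,\iota t),\iota t)$, and define $\psi$ by $\Gamma_\psi=G\Gamma_\phi\Xi$. Then
\begin{equation}\label{e.der}
\partial_v\psi=A\,(\partial_v\phi\circ\Xi)\,B^{-1}+E_2,\qquad
\partial_t\psi=s\,(A+E_3)\,(\partial_t\phi\circ\Xi),
\end{equation}
where $\|E_2\|_*$ and $\|E_3\|_*$ are $O(\eta)$. Also $\|D\Xi-T\|_*=O(\eta)$ for $T=\operatorname{diag}(B^{-1},s\,\mathrm{Id})$. As $s\le\tau^{1/r}$, for small $\tau$ and $\eta$ we obtain
\[
\Lip\Xi\le\tfrac12,\qquad\|\partial_v\psi\|_*\le\kappa,\qquad\|\partial_t\psi\|_*\le C\Lambda N .
\]

\emph{Step 2: approximation by a polynomial in $t$ alone.} By \eqref{e.der}, for $0\le i\le q$,
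\[
D^i\partial_t\psi=sA\,\big((D^i\partial_t\phi)\circ\Xi\big)\,T^{\otimes i}+O(\eta N)\quad\text{in the $C^\alpha$ norm.}
\]
So the partial derivatives of $\partial_t\psi$ of order at most $q$ that involve $v$ are bounded by $\tau N+O(\eta N)$. The $\alpha$-H\"older constant of $D^q\partial_t\psi$ is at most $s\|A\|\|T\|^{r-1}N+O(\eta^\alpha N)$. Here $\|T\|=\max\{s,\|B^{-1}\|\}$, and
\[
s^r\|A\|\le\tau,\qquad s\|A\|\|B^{-1}\|^{r-1}\le\big(\max\{1,\|A\|\}^{1/r}\|B^{-1}\|\big)^{r-1}\le\tau^{r-1}.
\]
Let $P$ be the Taylor polynomial of degree $q+1$ of $\psi(0,\cdot)$ at $0$, and put $R(v,t)=\psi(v,t)-P(t)$. The function $R$ and its pure $t$-derivatives up to order $q+1$ vanish at the origin. With the preceding bounds, this gives, for small $\tau$ and $\eta$,
\begin{equation}\label{e.R}
\|\partial_vR\|_*\le\kappa,\qquad\|\partial_tR\|_*\le\kappa N,\qquad|R|\le\tfrac14 .
\end{equation}
Each point to be covered in (i) is, for some cell, of the form $\Xi(v',t^*)$ with $\Gamma_\psi(v',t^*)\in\cO$. In particular $|P(t^*)|\le1/2$.

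We will choose maps $\vartheta:Q\to Q$ with $\|D\vartheta\|_*\le1$ and set
\[
\theta=\iota\circ\vartheta,\qquad\phi_\theta(v,t)=\psi(v,\vartheta t),\qquad\Xi_\theta(v,t)=\Xi(v,\vartheta t).
\]
We discard those $\phi_\theta$ without marked points. By \eqref{e.R},
\[
\|\partial_v\phi_\theta\|_*\le C\kappa,\qquad N(\phi_\theta)\le\|D(P\circ\vartheta)\|_*+C\kappa N .
\]
So $\phi_\theta$ is a strip whenever $\|D(P\circ\vartheta)\|_*\le1/2$. Property (iii) follows from \eqref{e.der}.

\emph{Step 3: the case $a\ge2$.} Apply Lemma~\ref{l.YG}, with $\ell=q+2$, to the graph of $P$ over $\{t\in Q:|P(t)|\le1\}$. After a bounded subdivision we get maps $\vartheta$ that cover this set and satisfy the required bounds. This proves (i) and (ii). The two functions in (iv) are related by $V'(v)=(A+E_3(v,\vartheta t))\,V(\xi(v,\theta t))$. As $r\ge2$, we get $\Lip V'\le(\tau+O(\eta))\|V\|_{\Lip}$, which gives (iv).

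\emph{Step 4: the case $a=1$.} If $|P'(t^*)|\le2\kappa N$, let $\vartheta$ map $[0,1]$ affinely onto the component of $\{|P'|\le3\kappa N\}$ containing $t^*$. All norms on polynomials of bounded degree are equivalent, so $N(\phi_\theta)\le C\kappa N\le N/2$.

Otherwise take the component of $\{|P|\le1\}$ containing $t^*$. Divide it into a bounded number of equal intervals whose affine parametrizations satisfy $\|D(P\circ\vartheta)\|_*\le1/2$, and use one containing $t^*=\vartheta(t')$. Then
\[
N(\phi_\theta)\le C\Lambda N|\vartheta'|,\qquad|\partial_t\phi_\theta(v',t')|\ge\kappa N|\vartheta'|.
\]
So the inequality in (v) holds in both cases. The number of components is bounded in terms of $r$. Since $|P'|,|P''|\le C\Lambda N$, the components used have length at least $\kappa/(C\Lambda)$. This proves (i), (ii) and (v).
\end{proof}

We fix one such family for each pair $(G,\phi)$. A \emph{chain} is a sequence of strips $\phi_j$ with marked points $(v_j,t_j)$, $j\ge0$, each obtained from the preceding one by (i) through a map $\theta_j$. When $a=1$ the choice must satisfy (v). The \emph{width} of the chain at time $j$ is
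\[
w_j=m\big(\partial_t\phi_j(v_j,t_j)\big)\in[0,1].
\]
By (iii), and because $\|D\theta_j\|\le1$,
\begin{equation}\label{e.width}
w_j\le2\Lambda w_{j-1},\qquad w_j\le2\Lambda\,m(D\theta_j(t_j)).
\end{equation}
The next lemma shows that thinness at one point spreads along the strong unstable direction.

\begin{lemma}\label{l.spread}
For each $i\ge1$ there is $K_i$ such that every chain satisfies the following at all times $j\ge i$. If $a=1$, then $N(\phi_j)\le K_iw_j+2^{1-i}$. If $a\ge2$, there is a unit vector $e$ with $\|\partial_t\phi_j(\cdot,t_j)e\|_\infty\le K_iw_j+2^{1-i}$.
\end{lemma}

\begin{proof}
If $a=1$, then $w_{l-1}\le2\Lambda'K_0w_l$ for all $l$, and it suffices to iterate (v) $i$ times.

If $a\ge2$, let $e_j$ be a unit vector realizing $w_j$. Put $e_{l-1}=D\theta_l(t_l)e_l$ and $V_l=\partial_t\phi_l(\cdot,t_l)e_l$. Then $\|V_l\|_{\Lip}\le2$. By (iii) and (iv),
\[
|V_l(v_l)|\le(2\Lambda')^{j-l}w_j,\qquad
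\|V_l\|_{\Lip}\le|V_l(v_l)|+3\Lip V_l\le|V_l(v_l)|+\tfrac12\|V_{l-1}\|_{\Lip}.
\]
Iterate the last inequality $i$ times.
\end{proof}

\section{Entropy of thin strips}\label{s.thin}

Let $f$ be $C^r$ and partially hyperbolic. Let $1\le a\le\dim E^c$, with $r\ge2$ if $a\ge2$, and put $k=u+a$. Define
\[
\hh_1(f)=h^u(f)+\frac{\lambda^c(f)}r,\qquad\hh_a(f)=h^{u,a-1}_r(f)+\frac{d^3\lambda(f)}r\quad(a\ge2).
\]
Fix $\gamma\in(0,1)$. From now on, constants $C$ depend only on $M$, $f$ and $r$. In particular they do not depend on $\gamma$, or on the numbers $p$ and $\epsilon$ chosen next.

\subsection{Chains along orbits}
Choose an integer $p\ge1/\gamma$ so large that
\[
\|Df^{-p}|E^{uu}_{f^px}\|\max\{1,\|Df^p|E^{cs}_x\|\}\le\tau/4\quad\text{for all }x,
\]
and that $\Lambda:=2\max\{1,\|Df^p|E^{cs}\|_\infty\}\le e^{p(\lambda^c(f)+\gamma)}$. Put $\Lambda'=4\|Df^{-p}\|_\infty$. Then
\begin{equation}\label{e.cost}
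C_0S^a\le e^{p(a\lambda^c(f)/r+C\gamma)}.
\end{equation}

For $y\in M$, let $I_y:\R^d\to T_yM$ send $\R^u$ and $\R^{d-u}$ isometrically onto $E^{uu}_y$ and $E^{cs}_y$. The chart of scale $\epsilon$ at $y$ is $\Phi_y=\exp_y\circ\,\epsilon I_y$. The set $\Phi_y(\cO)$ contains the ball of radius $\epsilon/C$ about $y$. Using a maximal separated set, we get a finite set $X$ and a Borel map $y:M\to X$ such that $x\in\Phi_{y(x)}(\cO)$, and such that $y(\cdot)$ takes at most $C$ values on each ball of radius $\epsilon$.

Take $\epsilon$ small and let $g$ lie in a small neighborhood $\cV$ of $f$. Then $G=\Phi_{y'}^{-1}g^p\Phi_y$ is admissible whenever $g^p\Phi_y(\cO)$ meets $\Phi_{y'}(\cO)$. Indeed, $\|DG-DG(0)\|_*\to0$ uniformly as $\epsilon\to0$, and $DG(0)$ is nearly block diagonal because the splitting of $f$ is continuous. The same holds at all smaller scales, and also when the target scale is twice the source scale.

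Let $\phi_0$ be a strip in the chart at $y_0\in X$, and let $x_0\in M$ be the image of a marked point. Put $x_j=g^{pj}x_0$, and $y_j=y(x_j)$ for $j\ge1$. Lemma~\ref{l.step} gives a chain with
\[
x_j=\sigma_j(v_j,t_j),\qquad\sigma_j:=\Phi_{y_j}\circ\Gamma_{\phi_j}.
\]
We call it a \emph{$g$-chain}. It can be chosen as a Borel function of $x_0$. Its \emph{code} of length $J$ is $(y_j,\theta_j)_{1\le j\le J}$. Together with $(y_0,\phi_0)$, the code determines $\sigma_1,\dots,\sigma_J$. By (i),
\begin{equation}\label{e.back}
g^{-pi}\circ\sigma_j=\sigma_{j-i}\circ\Xi_{\theta_{j-i+1}}\circ\dots\circ\Xi_{\theta_j}\qquad(0\le i\le j).
\end{equation}
Hence two chains with the same initial strip and the same code of length $J$ are at distance at most $C2^{j-J}$ at time $j\le J$, measured along the image of $\sigma_j$. Moreover $\|D\sigma_{j-i}\|\le C\epsilon$ and $m(D\sigma_j(v_j,t_j))\ge\epsilon w_j/C$. So the image $F_j$ of $D\sigma_j(v_j,t_j)$ satisfies
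\begin{equation}\label{e.hyp}
w_j\,\|Dg^{-pi}|F_j\|\le C2^{-i}\qquad(0\le i\le j).
\end{equation}

\subsection{Initial strips}\label{ss.start}
Let $g\in\cV$. Let $\sigma(v,t)$ be a map into $M$, defined on the ball of radius $1/K$ in $\R^u\times\R^a$, with $\|D\sigma\|_*\le K$. Suppose that $\partial_v\sigma(0)$ has image $E^{uu}_g$ and conorm at least $1/K$.

Work in the chart of scale $\epsilon'=2^{-j_1}\epsilon$ at $\sigma(0)$. Restrict $t$ to a cube of side $c\epsilon'$ centered at $0$, rescaled to $Q$, and use the first coordinate of the chart as the variable $v$. If $j_1$ is large and $c$ is small in terms of $K$, the inverse function theorem shows that we get a strip. All parameters in a neighborhood of $0$ of uniform size correspond to marked points.

Now apply Lemma~\ref{l.step} $j_1$ times, doubling the scale at each step. We find that $g^{pj_1}\circ\sigma$ sends this neighborhood to images of marked points of boundedly many strips of scale $\epsilon$. These strips lie in the image of $g^{pj_1}\circ\sigma$. If $\sigma$ is independent of one of the $t$-variables, then by \eqref{e.width} all chains starting in these strips have width zero.

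\subsection{Counting codes}

\begin{proposition}\label{p.thin}
For every large $L$ there are $\delta_L>0$, $j_L\ge1$ and a neighborhood $\cV_L\subset\cV$ of $f$ with the following property. Let $g\in\cV_L$ and $j\ge j_L$. Among the $g$-chains with given $(y_j,\phi_j)$ and with $w_j\le\delta_L$, the sequence $(y_i,\theta_i)_{j<i\le j+L}$ takes at most $e^{Lp(\hh_a(f)+C\gamma)}$ values.
\end{proposition}

\begin{proof}
Call $\sigma=\Phi_y\Gamma_\phi$ \emph{exact} if $\phi$ is a strip and $\partial_v\sigma$ has image $E^{uu}_f$ everywhere. Its \emph{singular set} is $\sigma(\D\times Z)$, where $Z$ is defined as follows. For $a\ge2$, it is the set of $t$ such that $\partial_t\phi(\cdot,t)e\equiv0$ for some unit vector $e$. For $a=1$, it is $Q$ if $\partial_t\phi\equiv0$, and empty otherwise.

\emph{Step 1.} We claim that for all large $L$, the singular set of every exact $\sigma$ is covered by at most
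\begin{equation}\label{e.cover}
\exp\big(Lp\,(\hh_a(f)-a\lambda^c(f)/r+C\gamma)\big)
\end{equation}
open $(Lp+1,\epsilon/2)$-Bowen balls of $f$. For $a=1$ this follows from Lemma~\ref{l.uniform}.

Let $a\ge2$, and consider $\Psi:Q\to L^2(\D,\R^{d-u})$, $\Psi(t)=\phi(\cdot,t)$. On $Z$ we have $m(D\Psi)=0$. Put $c=a(u+2)/2$, and divide $Q$ into cubes of side $\rho$, where
\[
1/\rho=\big\lceil e^{Lp(\lambda(f)+\gamma)c/r}\big\rceil .
\]
On each cube, rescaled to $Q$, the map $\Psi$ is within $C\rho^r$ in the $C^1$ norm of its Taylor polynomial of degree $q+1$. Apply Lemma~\ref{l.Sard} to this polynomial with $\delta=C\rho^r$. We get a set $Y$ such that, for each $t\in Z$ in the cube, some $t'\in Y$ satisfies $\|\Psi(t)-\Psi(t')\|_{L^2}\le C\rho^{r/a}$.

The function $V=\Psi(t)-\Psi(t')$ is uniformly bounded and $2$-Lipschitz on $\D$, so $\|V\|_\infty^{u+2}\le C\|V\|_{L^2}^2$. Thus
\[
\|V\|_\infty\le C\rho^{r/c}\le Ce^{-Lp(\lambda(f)+\gamma)}.
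\]
For large $L$, the $f$-orbits of $\sigma(v,t)$ and $\sigma(v,t')$ therefore stay within $\epsilon/4$ up to time $Lp$.

By Lemma~\ref{l.YG}, $\sigma(\D\times Y)$ is covered by the images of at most $C$ members of $\cD^{a-1}_{r,K}(f)$, with $K$ independent of $\sigma$ and $L$. For large $L$, each image is covered by $e^{Lp(h^{u,a-1}_r(f)+\gamma)}$ Bowen balls of length $Lp+1$ and radius $\epsilon/4$. There are $\rho^{-a}$ cubes. Since $\lambda^c(f)\le\lambda(f)$ and $ac+a\le d^3$, the claim follows.

\emph{Step 2.} Fix such an $L$. We claim that, for suitable $\delta_L,j_L,\cV_L$, the points $x_j$ of the chains in the statement are covered by at most \eqref{e.cover} balls of the same kind. Otherwise there are counterexamples with $g\to f$, $j\to\infty$ and $\delta_L\to0$. Along a subsequence, $y_j$ is constant and $\sigma_j$ converges in $C^1$ to some $\sigma=\Phi_y\Gamma_\phi$.

The maps $\Xi_\theta$ send disks $\{t=\text{const}\}$ into such disks. By \eqref{e.back}, all backward $Df^p$-iterates of the image of $\partial_v\sigma$ are then uniformly transverse to $E^{cs}$. By domination, $\sigma$ is exact. By Lemma~\ref{l.spread}, every accumulation point of the points $x_j$ lies in the singular set of $\sigma$. So the open cover from Step~1 eventually contains all of them, a contradiction.

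Finally shrink $\cV_L$ so that $g^i$ and $f^i$ are $\epsilon/2$-close for $0\le i\le Lp$. Each ball then gives at most $C^L$ sequences $(y_i)$. Each of these gives at most $(C_0S^a)^L$ sequences $(\theta_i)$. We conclude by \eqref{e.cost} and $p\ge1/\gamma$.
\end{proof}

\begin{corollary}\label{c.usc}
$\limsup_{g\to f}h^{u,a-1}_r(g)\le\hh_a(f)$.
\end{corollary}

\begin{proof}
Fix a large $L$, a map $g\in\cV_L$ and $K>0$. Given $\sigma\in\cD^{a-1}_{r,K}(g)$, add a dummy variable and extend $\sigma$ slightly beyond its domain, with comparable bounds. By Section~\ref{ss.start}, a fixed iterate of its image is covered by the marked points of boundedly many strips whose chains have width zero. By Proposition~\ref{p.thin}, they have $O(e^{Jp(\hh_a(f)+C\gamma)})$ codes of length $J$, uniformly in $\sigma$. Given $\rho>0$, there is $J'$ such that points of one strip with the same code of length $J+J'$ lie in one $(Jp,\rho)$-Bowen ball. Hence $h^{u,a-1}_r(g)\le\hh_a(f)+C\gamma$, and $\gamma$ is arbitrary.
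\end{proof}

\section{Entropy of limit measures}

Let $\hat M$ be the compact bundle of all linear subspaces of the tangent spaces, and let $\hat f$ be the map induced by $Df$. The \emph{unstable lift} $\hat\nu$ of an invariant measure $\nu$ is its image under $x\mapsto(x,E^u(x))$. Here $E^u(x)$ is the sum of the Oseledets spaces with positive exponents. Stable lifts are defined likewise. Put
\[
\cE=\Big\{(x,F)\in\hat M:\ \dim F=k,\ \ \limsup_{i\to\infty}\tfrac1i\log\|Df^{-i}|F\|<0\Big\}.
\]

\begin{theorem}\label{t.entropy}
In the setting of Section~\ref{s.thin}, let $f_n\to f$. Let $\nu_n$ be ergodic for $f_n$, with at most $k$ positive exponents. Suppose that $\hat\nu_n\to\hat\mu$ and $h_{\nu_n}(f_n)\to h_\infty$. Then for every $\gamma\in(0,1)$ there is an $\hat f$-invariant measure $\hat\mu_1\le\hat\mu$, carried by $\cE$ and of mass $1-\beta\in[0,1]$, whose projection $\mu_1$ satisfies
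\[
h_\infty\le h_{\mu_1}(f)+\beta\,\hh_a(f)+C\gamma .
\]
\end{theorem}

\begin{proof}
Let $\mu$ be the projection of $\hat\mu$. Choose $p$ and the charts as in Section~\ref{s.thin}.

\emph{Step 1: codes carry the entropy.} Fix a large $n$. Take a typical conditional measure of $\nu_n$ on an unstable manifold, and a point of its support. Parametrize the manifold near this point as in Section~\ref{ss.start}, with dummy variables if its dimension is less than $k$. We find a set of positive conditional measure which some $f_n^{pj_1}$ sends to marked points of a single strip. This strip lies in an unstable manifold.

Let $\zeta=\zeta_n$ be the normalized restriction of the conditional measure to this set. We regard the $f_n$-chains as random, with law given by $\zeta$. Let $\cC_J$ be the partition by codes of length $J$. By the remark after \eqref{e.back}, for each $\rho>0$ there is $J'$ such that $\cC_{J+J'}(x)\subset B^u(x,Jp,\rho)$ for all $J$. By (P3) and Fatou's lemma,
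\begin{equation}\label{e.lower}
\liminf_{J\to\infty}\tfrac1JH_\zeta(\cC_J)\ge p\,h_{\nu_n}(f_n).
\end{equation}
Write $\hat x_j=(x_j,E^u(x_j))$. If $w_j>0$, then $E^u(x_j)$ has dimension $k$ and equals the space $F_j$ in \eqref{e.hyp}.

\emph{Step 2: the measure $\hat\mu_1$.} Let $\PP_n$ be the average, over $0\le j<J_n$, of the laws of $(\hat x_{j+i},w_{j+i})_{i\ge0}$ on $(\hat M\times[0,1])^{\mathbb N}$. By \eqref{e.lower} and Birkhoff's theorem, we can choose $J_n\ge n$ such that:
\begin{itemize}
\item $H_\zeta(\cC_{J_n})/J_n\ge p\,h_{\nu_n}(f_n)-1/n$;
\item the $\PP_n$-law of $\hat x_0$, averaged under $\hat f_n^i$ for $0\le i<p$, is $1/n$-close to $\hat\nu_n$.
\end{itemize}
Along a subsequence, $\PP_n$ converges to a shift-invariant probability $\PP$. Almost surely $\hat x_1=\hat f^p\hat x_0$ and $w_1\le2\Lambda w_0$. So $\{w_1>0\}\subset\{w_0>0\}$ modulo null sets, and by stationarity the event $\{w_0>0\}$ is invariant modulo null sets.

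Let $\hat m_1$ be the law of $\hat x_0$ under $\PP|\{w_0>0\}$, and let $m_1$ be its projection. Put
\[
\beta=\PP(w_0=0),\qquad\hat\mu_1=\frac1p\sum_{0\le i<p}\hat f^i_*\hat m_1 .
\]
Then $\hat\mu_1\le\hat\mu$ is invariant, and $h_{m_1}(f^p)=p\,h_{\mu_1}(f)$. Write $\hat x_0=(x_0,F)$. Passing to the limit in \eqref{e.hyp} and using stationarity, we have almost surely
\[
w_0\,(k-\dim F)=0,\qquad w_0\|Df^{-pi}|F\|\le C2^{-i}\quad\text{for all }i\ge0 .
\]
Thus $\hat\mu_1$ is carried by $\cE$.

\emph{Step 3: a threshold and a partition.} For small $\delta_*>0$, let $\omega$ be the largest reciprocal of an integer with
\[
\omega\le1/S,\qquad(2\sqrt a\,\Lambda\omega/\delta_*)^\alpha\le\delta_*/2 .
\]
Then $|\log\omega|=O(|\log\delta_*|)$ as $\delta_*\to0$. Consider the upper semicontinuous function
\[
\varphi(w,w')=a\log S\cdot\mathbf 1_{\{w\le\delta_*\}}+a|\log\omega|\cdot\mathbf 1_{\{w\le\delta_*\le w'\}}.
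\]
Since $w_1\le2\Lambda w_0$, Fubini's theorem gives
\[
\int_0^1\PP(w_0\le z\le w_1)\,\frac{dz}z\le\log(2\Lambda).
\]
The function $1/(z|\log z|)$ is not integrable at $0$. Hence $|\log z|\,\PP(w_0\le z\le w_1)$ has lower limit $0$ as $z\to0$. Also $\PP(0<w_0\le z)\to0$. So we can fix $\delta_*$ with
\begin{equation}\label{e.phi}
\int_{\{w_0>0\}}\varphi(w_0,w_1)\,d\PP\le1 .
\end{equation}
Next fix a finite partition $\cP$ of $M$ with $\mu$-null boundaries, whose diameter is small compared with $\epsilon\delta_*\omega$. Let $\cP_j^L$ be the partition according to the atoms of $\cP$ containing $x_j,\dots,x_{j+L}$.

\emph{Step 4: recovering the code from the orbit.} Call a time $i$ \emph{thick} if $w_i>\delta_*$. Fix an atom of $\cC_j\vee\cP_j^L$, and fix the set of thick times in $[j,j+L]$. Let $n_1$ be the number of non-thick $i\in[j,j+L)$, and let $n_2$ be the number of these for which $i+1$ is thick. We claim that the number of compatible atoms of $\cC_{j+L}$ is at most
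\begin{equation}\label{e.thick}
C^L\,S^{an_1}\,\omega^{-a(n_2+1)} .
\end{equation}

Divide $Q$ into \emph{boxes} of side $\omega$. Along with the code, we record at each thick time $i$ a box containing $t_i$. At time $j$ there are at most $\omega^{-a}$ choices. Suppose the record is known up to time $i$. There are at most $C$ choices for $y_{i+1}$. If $i$ is not thick, there are at most $C_0S^a$ choices for $\theta_{i+1}$, and $\omega^{-a}$ choices for the next box if one is needed.

Suppose $i$ is thick, with box $I$. As $I$ meets at most $3^a$ cells, there are at most $3^aC_0$ choices for $\theta=\theta_{i+1}$. It remains to show that, if $i+1$ is thick too, there are at most $C$ choices for the next box. By \eqref{e.width}, $t_{i+1}$ lies in
\[
Y=\{t\in Q:\ \theta(t)\in I,\ \ m(D\theta(t))\ge\delta_*/(2\Lambda)\}.
\]
Let $t^*$ be a corner of $I$. The graph of $(\theta-t^*)/\omega$ over $Y$ is compact and semi-algebraic, of complexity at most $C$. Lemma~\ref{l.YG} covers $Y$ by at most $C$ maps $\vartheta:Q\to Y$ with $\|D(\theta\circ\vartheta)\|\le\omega$. They satisfy $\|D\vartheta\|\le2\Lambda\omega/\delta_*$.

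Let $(v,t)$ and $(v',t')$ be two possible values of $(v_{i+1},t_{i+1})$, with $t,t'$ in the image of the same $\vartheta$. Then $|t-t'|^\alpha\le\delta_*/2$. For $\phi=\phi_{i+1}$ we have $m(\partial_t\phi(v,t))>\delta_*$ and $N(\phi)\le1$. Therefore
\[
\tfrac12\delta_*|t-t'|\le|\phi(v,t)-\phi(v,t')|\le|\phi(v,t)-\phi(v',t')|+|v-v'|\le C\diam\cP/\epsilon .
\]
By the choice of $\cP$, $|t-t'|\le\omega$. This proves the claim.

\emph{Step 5: conclusion.} Fix a large $L$, and $0<\delta\le\delta_L$ with $\PP(w_0=\delta)=0$. Let $T_j=\{w_j\le\delta\}$. To bound $H_\zeta(\cC_{j+L}\mid\cC_j)$, first condition on $T_j$ or its complement, at cost $\log2$. On $T_j$ use Proposition~\ref{p.thin}. On $T_j^c$ condition also on $\cP_j^L$ and on the set of thick times, which has at most $2^{L+1}$ values, and use \eqref{e.thick}. For large $n$ and $j\ge j_L$ we obtain
\begin{align*}
H_\zeta(\cC_{j+L}\mid\cC_j)\le{}&\zeta(T_j)\,Lp\,(\hh_a(f)+C\gamma)+H_{\zeta|T_j^c}(\cP_j^L)\\
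&+CL+a|\log\omega|+\sum_{i=j}^{j+L-1}\int_{T_j^c}\varphi(w_i,w_{i+1})\,d\zeta .
\end{align*}
Average over $0\le j<J_n$. Each step of the code has at most $C_0S^a\#X$ outcomes, so the terms with $j<j_L$ are negligible as $n\to\infty$. For the same reason, the inequality
\[
\sum_{j<J_n}H_\zeta(\cC_{j+L}\mid\cC_j)\ge L\big(H_\zeta(\cC_{J_n})-H_\zeta(\cC_L)\big)
\]
shows that the averaged left side has lower limit at least $Lp\,h_\infty$.

On the right, we use concavity of entropy and the fact that the relevant boundaries are $\PP$-null. Each of the $L$ averaged integrals has upper limit at most $1$. This follows from upper semicontinuity of $\mathbf 1_{\{w_0\ge\delta\}}\varphi(w_i,w_{i+1})$, invariance of $\{w_0>0\}$, and \eqref{e.phi}. Thus
\[
Lp\,h_\infty\le\PP(w_0\le\delta)\,Lp\,(\hh_a(f)+C\gamma)+H_{\PP|\{w_0>\delta\}}(\cP_0^L)+CL+a|\log\omega| .
\]
Let $\delta\to0$, divide by $L$, and let $L\to\infty$. Since $\cP$ and $\omega$ do not depend on $L$,
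\[
p\,h_\infty\le\beta p\,(\hh_a(f)+C\gamma)+h_{m_1}(f^p)+C .
\]
Dividing by $p\ge1/\gamma$ finishes the proof.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

\begin{theorem}\label{t.criterion}
In the setting of Section~\ref{s.thin}, suppose that:
\begin{enumerate}
\item[(H1)] $h(f)>\hh_a(f)$;
\item[(H2)] there is $h_0<h(f)$ such that, for $g$ near $f$, every ergodic measure of $g$ with entropy above $h_0$ has at most $k$ nonnegative exponents.
\end{enumerate}
Then $f$ is SPR and has a finite, nonzero number of MMEs. They are hyperbolic, with $k$ positive exponents. The topological entropy is continuous at $f$, and no $g$ near $f$ has more MMEs than $f$.
\end{theorem}

\begin{proof}
Call a sequence $(f_n,\nu_n)$ \emph{maximizing} if $f_n\to f$, $\nu_n$ is ergodic for $f_n$, and $\liminf h_{\nu_n}(f_n)\ge h(f)$. We pass to subsequences freely, so that $\nu_n\to\mu$, $h_{\nu_n}(f_n)\to h_\infty$, and the stable and unstable lifts converge. Exponents are denoted $\chi_1\ge\dots\ge\chi_d$.

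\emph{Step 1: convergence of the Oseledets spaces.} By (H2), Theorem~\ref{t.entropy} applies and gives
\[
h(f)\le h_\infty\le h_{\mu_1}(f)+\beta\hh_a(f)+C\gamma\le(1-\beta)h(f)+\beta\hh_a(f)+C\gamma .
\]
By (H1), $\beta\to0$ as $\gamma\to0$. Since $\hat\mu_1\le\hat\mu$, we get $\hat\mu(\cE)=1$ and $h_\mu(f)=h_\infty=h(f)$.

In particular, MMEs exist and $h$ is upper semicontinuous at $f$. For large $n$, the measure $\nu_n$ has exactly $k$ positive exponents, so it is hyperbolic by (H2). Constant sequences show that the same holds for every MME of $f$. By (P2) and the persistence of hyperbolic sets, $h$ is also lower semicontinuous at $f$.

Almost every ergodic component of $\mu$ is an MME. So $\hat\mu(\cE)=1$ means that $\hat\mu$ is the unstable lift of $\mu$. Hence the sums of the positive exponents of $\nu_n$ converge to $\int\sum_{i\le k}\chi_i\,d\mu$. Let $\hat\mu'$ be the limit of the stable lifts. Subtracting from $\int\log|\det Df_n|\,d\nu_n$, we find
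\[
\int\log\Jac(Df|F)\,d\hat\mu'(x,F)=\int\sum_{i>k}\chi_i\,d\mu .
\]
At a typical point $x$, the volume growth rate of a $(d-k)$-plane $F$ is at least $\sum_{i>k}\chi_i(x)$, with equality only for $F=E^s(x)$. By Birkhoff's theorem, $\hat\mu'$ is the stable lift of $\mu$.

For each $N$ we have $\chi_{k+1}(\nu_n)\le\frac1N\int\log\|Df_n^N|E^s\|\,d\nu_n$. It follows that $\limsup\chi_{k+1}(\nu_n)\le\int\chi_{k+1}\,d\mu<0$. Likewise $\liminf\chi_k(\nu_n)>0$. Applying this to sequences of MMEs of $f$, we find $\chi>0$ such that no MME of $f$ has an exponent in $[-3\chi,3\chi]$.

\emph{Step 2: uniform Pesin blocks.} Fix $\varepsilon>0$ and a maximizing sequence as above. Put $c=2\chi+\sup_n\log\|Df_n^{\pm1}\|_\infty$, and take $\eta\in(0,1)$ with $2c\eta\le\min\{\chi,\varepsilon\}$. By Step~1 there is $N$ such that
\[
Z_n=\big\{x:\ \max\{\|Df_n^N|E^s(x)\|,\|Df_n^{-N}|E^u(x)\|\}\ge e^{-2\chi N}\big\}
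\]
has $\nu_n$-measure less than $\eta/4$ for large $n$. Apply the maximal ergodic inequality to $f_n$ and to $f_n^{-1}$. We get a set of measure greater than $1/2$ whose points visit $Z_n$ at most $2\eta(j+1)$ times during $[-j,j]$, for every $j\ge0$.

For such a point, consider an orbit segment of length $l$ starting at time $i$, in either direction. Cut it into blocks of length $N$ and two shorter end pieces. For one of the $N$ possible offsets, at most $2\eta(|i|+l+1)/N$ blocks start in $Z_n$. So the logarithms of both norms in the definition of a Pesin block are at most
\[
-2\chi l+c\big(2N+2\eta(|i|+l+1)\big)\le-\chi l+\varepsilon|i|+c(2N+2).
\]
With $K=e^{c(2N+2)}$, we conclude that
\begin{equation}\label{e.block}
\nu_n(\cB_K(f_n))>1/2\quad\text{for all large }n .
\end{equation}

If $f$ were not SPR, then for some $\varepsilon$ there would be a maximizing sequence $(f,\nu_n)$ with $\nu_n(\cB_n(f))\le1/2$. This contradicts \eqref{e.block}.

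Now fix $\varepsilon$ as in (P1). If $f$ had infinitely many MMEs, then infinitely many of them would charge a single block. By (P1), two of them would be homoclinically related to the same periodic orbit, contradicting (P2).

\emph{Step 3: the number of MMEs.} Let $\mu^1,\dots,\mu^\ell$ be the MMEs of $f$, and let $O_j$ be a periodic orbit homoclinically related to $\mu^j$. For $\mu^j$-almost every $x$, there are transverse intersections of $W^u(x)$ with $W^s(O_j)$ arbitrarily close to $x$ in $W^u(x)$. Indeed, the leaf distance to the set of such intersections tends to zero along backward orbits, so it vanishes by Poincar\'e recurrence. The same holds with $s$ and $u$ exchanged.

Let $f_n\to f$ and let $\nu_n$ be an MME of $f_n$. The sequence is maximizing, because $h$ is continuous at $f$. By \eqref{e.block}, a subsequence of $\nu_n|\cB_K(f_n)$ converges to a nonzero measure carried by $\cB_K(f)$. This measure is bounded above by $\mu$, which is a convex combination of the $\mu^j$. Choose a point $x$ of its support that is typical, in the above sense, for some $\mu^j$.

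By (P1), there is a neighborhood $V$ of $x$ such that, for large $n$, the local manifolds of all points of $V\cap\cB_K(f_n)$ cross transversally the invariant manifolds of the continuation $O_j(f_n)$. This set has positive $\nu_n$-measure for large $n$. So, along a subsequence, $\nu_n$ is homoclinically related to $O_j(f_n)$.

If each $f_n$ had $\ell+1$ distinct MMEs, successive extractions would give two of them related to the same orbit. This contradicts (P2).
\end{proof}

In both main theorems, the hypothesis for $r=\infty$ implies the hypothesis for some finite $r$. So we may assume $r<\infty$.

\begin{proof}[Proof of Theorem~\ref{A}]
Take $a=1$. Then (H1) is part of \eqref{e.A}. Fix $h_0$ with $h^s(f)<h_0<h(f)$. By (P4) applied to inverses, an ergodic measure of a nearby $g$ with entropy above $h_0$ has a negative center exponent. As $\dim E^c=2$, this is (H2). So Theorem~\ref{t.criterion} applies to $f$ and gives (b).

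The functions $h^u$, $h^s$ and $\lambda^c$ are upper semicontinuous, the last by subadditivity. Since $h$ is continuous at $f$, condition \eqref{e.A} holds near $f$. Theorem~\ref{t.criterion}, applied to each nearby map, gives (a) and (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The hypothesis implies
\begin{equation}\label{e.two}
h(f)>\max\{\hh_a(f),\hh_b(f^{-1})\}.
\end{equation}
This contains (H1), and we claim that it implies (H2). Otherwise there is a maximizing sequence in which each $\nu_n$ has fewer than $d-k=\dim E^{ss}+b$ negative exponents. Apply Theorem~\ref{t.entropy} to a subsequence of $(f_n^{-1},\nu_n)$, with $b$ in place of $a$. For dimension reasons $\hat\mu(\cE)=0$, so $\beta=1$ for every $\gamma$. Hence $h(f)\le\hh_b(f^{-1})$, a contradiction.

Thus Theorem~\ref{t.criterion} applies to every map satisfying \eqref{e.two}. By Corollary~\ref{c.usc} and the upper semicontinuity of $\lambda$,
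\[
\limsup_{g\to f}\hh_a(g)\le h^{u,a-1}_r(f)+2d^3\lambda(f)/r,
\]
and similarly for the inverses. As $h$ is continuous at $f$, \eqref{e.two} holds near $f$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
If $d_u$ or $d_s$ were zero, then $h(f)=0$ and both would be zero. So $d_u,d_s\ge1$. Apply Theorem~\ref{B} with $r=\infty$, $E^c=TM$, $a=d_u$ and $b=d_s$.
\end{proof}

\begin{remark}\label{r.BLT}
Suppose, as in \cite{BLT26}, that $f$ is $C^\infty$ and $\Lambda_j(f)<h(f)$ for all $j<d$ other than one index $k$. Take $E^c=TM$ and $a=k$. Ruelle's inequality and the upper semicontinuity of the $\Lambda_j$ give (H2). Buzzi's bound $h^{k-1}_{\rm top}(f)\le\max_{j<k}\Lambda_j(f)$ \cite{Buz98,Buz09} gives (H1) for large $r$. So Theorem~\ref{t.criterion} applies to these maps.
\end{remark}

\section{Examples and sharpness}\label{s.examples}

Let $g$ be a surface diffeomorphism. Let $A$ be an Anosov diffeomorphism of $\mathbb T^2$ whose contraction and expansion dominate those of $g$. Then $f=A\times g$ is partially hyperbolic with two-dimensional center, and
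\[
h^u(f)=h^s(f)=h(A),\qquad h(f)=h(A)+h(g),\qquad\lambda^c(f)=\Lambda_1(g).
\]
Every MME of $f$ projects to an MME of $g$, and every MME of $g$ is such a projection. The choice $g=\mathrm{id}$ shows that the inequality \eqref{e.A} must be strict.

\subsection{The margin is optimal}
Let $1<r<\infty$ and $c<1/r$. Buzzi \cite{Buz14} constructed $C^r$ surface diffeomorphisms $g$ with no MME and with $h(g)>c\Lambda_1(g)$. Then $f=A\times g$ satisfies
\[
h(f)>\max\{h^u(f),h^s(f)\}+c\lambda^c(f)
\]
and has no MME, so (a) fails. If $r$ is an integer, (b) fails as well, since $f$ is a $C^r$ limit of $C^\infty$ diffeomorphisms and these have MMEs \cite{New89}.

\subsection{The $C^1$ topology is too weak}
Let $g$ be a $C^\infty$ surface diffeomorphism equal to the identity outside three disjoint disks. In the first disk let it have entropy $\log2$ and a unique MME. In the other two let it be the same time-one map of a Hamiltonian flow, with a homoclinic loop at a saddle of exponent greater than $\log2$. Then $A\times g$ has one MME, provided the first disk carries a standard horseshoe and no other entropy.

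Newhouse's perturbation \cite{New78} is smooth and arbitrarily $C^1$-small, and it creates entropy close to the exponent of the saddle. Performing it identically in the last two disks gives at least two MMEs. So (b) and (c) fail in every $C^1$ neighborhood of $A\times g$, even among $C^\infty$ maps.

\subsection{Open sets not covered by the earlier criteria}
Let $g$ be $C^\infty$, with positive entropy and a fixed point with nonreal eigenvalues. Let $A_0$ be a $C^\infty$ Anosov diffeomorphism of $\mathbb T^2$ with a fixed point whose unstable exponent exceeds $h(A_0)$. If $A$ is a large power of $A_0$, then $f=A\times g$ satisfies \eqref{e.A} with $r=\infty$. It also has a fixed point with an exponent greater than $h(f)$ and with nonreal center eigenvalues.

Let $f'$ be $C^\infty$ close to $f$. Then Theorem~\ref{A} applies to $f'$, and the center of $f'$ has no dominated splitting. Moreover $\Lambda_1(f')>h(f')$ by (c). Since the MMEs have two positive exponents, Ruelle's inequality gives $\Lambda_2(f')\ge h(f')$. So the condition of \cite{BLT26} fails too.

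\subsection{Derived from Anosov diffeomorphisms}
Let $f$ be a $C^\infty$ partially hyperbolic diffeomorphism of $\mathbb T^4$ with one-dimensional strong foliations whose lifts are quasi-isometric. Suppose its linear part $A$ is hyperbolic, with two-dimensional unstable space.

As in \cite[Section 6]{MPP25}, quasi-isometry bounds $h^u(f)$ and $h^s(f)$ by the logarithms of the spectral radii of $A$ and $A^{-1}$. That argument uses no splitting of the center. Both numbers are smaller than $h(A)\le h(f)$, so Theorem~\ref{A} applies. In class $C^\infty$, the finiteness statement of \cite[Theorem B]{MPP25} therefore holds without domination in the center.

\end{document}
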